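\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\norm}[1]{\left|#1\right|}
\newcommand{\ext}[1]{{\textstyle\bigwedge^{#1}}}
\newcommand{\lin}{\text{\textbf{\textsl{lin}}}}
\newcommand{\Kt}{\widetilde K}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{taller}[lemma]{$\!\!$}
\newenvironment{blanko}[1]{\begin{taller}{\normalfont\bfseries #1}\normalfont}{\end{taller}}

\title{Formal groups from homotopy linear algebra}
\author{Claude}
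\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a cardinality functor we mean an additive symmetric monoidal functor
from spans of homotopy-finite $\infty$-groupoids to modules over a ring.
We classify up to isogeny those over $\Z_p$, or over the Witt vectors of any
perfect field of characteristic $p$, which take connected $\infty$-groupoids
to local rings. They correspond bijectively to one-dimensional formal groups
of finite height, and each is isogenous to a specialisation of Morava
$E$-theory. Thus chromatic height, the Hopkins--Kuhn--Ravenel character
isomorphism and the Ravenel--Wilson exterior powers are forced by the
Beck--Chevalley rule and the K\"unneth formula.
\end{abstract}

\subjclass[2020]{18-XX, 55N22, 14L05, 11S15}
\maketitle

\small
\tableofcontents
\normalsize

\setcounter{section}{-1}

\section{Introduction}

\begin{blanko}{Homotopy cardinality (Quinn, Baez--Dolan).}
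An $\infty$-groupoid is \emph{finite} if it has finitely many components,
each with finite homotopy groups, almost all trivial. Its cardinality
\cite{Quinn}, \cite{BD} is the rational number
$$
\norm X=\sum_{x\in\pi_0X}\ \prod_{i>0}\norm{\pi_i(X,x)}^{(-1)^i}.
$$
\end{blanko}

\begin{blanko}{Spans and matrices (Baez--Hoffnung--Walker, G\'alvez--Kock--Tonks).}
Behind this number lies a functor \cite{BHW}, \cite{GKT}. It sends $X$ to
the vector space $\Q^{\pi_0X}$ and a span $X\leftarrow M\to Y$ to a matrix.
Sums go to direct sums, products to tensor products, and composition by
pullback to matrix multiplication. The number $\norm X$ is the matrix of
$1\leftarrow X\to1$. We call any functor with these properties, valued in
modules over a ring, a \emph{cardinality functor}.

In the introduction to \cite{GKT}, G\'alvez, Kock and Tonks name Euler
characteristic and multiplicative cohomology theories as other ways to
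measure size, and anticipate a unified theory. This raises the problem of
finding all cardinality functors, and of deciding whether cohomology theories
account for them.
\end{blanko}

\begin{blanko}{Chromatic cardinality (Hopkins--Kuhn--Ravenel, Hopkins--Lurie).}
A one-dimensional formal group of height $n$ in characteristic $p$ has an
associated cohomology theory $E$, Morava $E$-theory. By the ambidexterity
theorem of \cite{HL}, the groups $E^*(X)$ are functorial in spans of finite
$\infty$-groupoids. After inverting $p$ and extending scalars, $E^0(X)$
becomes the ring of functions on $\pi_0\Map(B\Z_p^n,X)$ \cite{HKR},
\cite{Lurie}. This isomorphism respects spans, so the size that $E$ assigns
to $X$ is $\norm{\Map(B\Z_p^n,X)}$ \cite{Lurie}, \cite{BCSY}, \cite{BM}. The
values on Eilenberg--Mac\,Lane spaces are exterior powers of the formal group
\cite{RW}, \cite{BL}, \cite{HL}.
\end{blanko}

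\medskip

This paper proves a converse to these results.

\begin{blanko}{From rational to $p$-adic coefficients.}
Let $p$ be any prime, $k$ a perfect field of characteristic $p$, and $W$ its
ring of Witt vectors; the basic case is $W=\Z_p$. Let $C$ be an algebraic
closure of $L=W[1/p]$. The values $R(X)$ of a cardinality functor are
automatically commutative rings. We call $R$ \emph{connected} if $R(X)$ is a
local ring whenever $X$ is connected, as happens for multiplicative
cohomology theories with local coefficient ring. Two cardinality functors
over $W$ are \emph{isogenous} if they become isomorphic over $L$.
\end{blanko}

\begin{theorem}\label{main}
Let $R$ be a connected cardinality functor over $W$.
\begin{enumerate}
\item The schemes $\Spec R(B\Z/p^r)$ are the torsion subgroups $\GG[p^r]$ of
a one-dimensional formal group $\GG$ over $W$, of finite height $n\geq1$.
\item Let $T$ be the Tate module of $\GG$, and $\pi\cong\Z_p^n$ its dual.
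There is a Galois-equivariant isomorphism of cardinality functors
$$
C\otimes_WR(X)\ \cong\ C^{\pi_0\Map(B\pi,X)}.
$$
In particular, $R$ assigns to $X$ the size $\norm{\Map(B\Z_p^n,X)}$.
\item For each $m\geq1$, the schemes $\Spec R(B^m\Z/p^r)$ form a
$p$-divisible group with Tate module $\ext mT$.
\end{enumerate}
Moreover, $R\mapsto\GG$ is a bijection from isogeny classes of connected
cardinality functors over $W$ to isomorphism classes of one-dimensional
formal groups of finite height over $W$. Its inverse is given by Morava
$E$-theory.
\end{theorem}

\begin{blanko}{Formal groups without spectra.}
The hypotheses involve no spectrum, no Mayer--Vietoris sequence and no
complex orientation: $R$ takes values in the ordinary category of modules.
The formal group is part of the conclusion. Its dimension is one because
$\Omega B\Z/p$ has $p$ elements, which fixes the discriminant of $R(B\Z/p)$.

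The main difficulty is to pass from $B\Z/p^r$ to arbitrary $X$. For
$E$-theory this is done by descent along flag bundles and by Eilenberg--Moore
arguments, neither of which is available here. Their place is taken by two
arithmetic constraints on $R$: a bound on ramification, and a bound on
Hodge--Tate weights.
\end{blanko}

\bigskip

The argument is divided as follows.

\medskip

After the preliminaries, Section~\ref{sec:zero} treats coefficients in $C$.
There, on $\infty$-groupoids whose homotopy groups are $p$-groups, a
cardinality functor is the homotopy cardinality of $\Map(K,-)$ for some
pro-$p$ homotopy type $K$. The rest of the paper determines $K$ when the
functor is defined over $W$.

\medskip

In Section~\ref{sec:formal} we construct the formal group, and with it a map
$K\to B\pi$. In Section~\ref{sec:ram} we show that the fibre of this map has
finite mod $p$ cohomology in each degree. Otherwise some $\Spec R(X)$ would
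have a point more ramified than self-duality permits. For odd $p$, these two
sections do not require $R$ to be connected.

\medskip

In Section~\ref{sec:conn} we show that the fibre is contractible when $R$ is
connected. Otherwise the weight $2$ would occur in a representation that can
only have the Hodge--Tate weights $0$ and $1$.

\medskip

Section~\ref{sec:E} completes the classification. It also shows that the
formal group need not exist over $\overline\Z_p$, and records what is left
open.

\begin{blanko}{Related work.}
The closest earlier work is the programme of Carmeli, Schlank and Yanovski
\cite{CSY} to explain chromatic phenomena by integration over finite
$\infty$-groupoids, building on Harpaz \cite{Harpaz}. They define height in
terms of the sizes of the $B^m\Z/p$ in a stable $\infty$-category. Character
theory in that setting is studied by Ragimov \cite{Ragimov}. Yuan \cite{Yuan}
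showed that stability and integration do not by themselves characterise the
chromatic examples. Theorem~\ref{main} gives a characterisation in which
stability is replaced by the K\"unneth formula over $W$.

The existence half of the classification is a routine consequence of
\cite{HL} and \cite{Lurie}. Section~\ref{sec:zero} is preparatory: it uses
Brown's representability argument \cite{Brown}, and is analogous to the
reconstruction of a weighted graph from its homomorphism counts \cite{FLS}.
Reading the dimension of a $p$-divisible group from a discriminant is due to
Tate \cite{Tate}, and excluding integral structures by bounding a different
is the method of Fontaine \cite{Fontaine}.
\end{blanko}

\section{Preliminaries on spans and group schemes}

\begin{blanko}{Finite $\infty$-groupoids and spans.}\label{principal}
Fibres, pullbacks and equalisers are meant in the homotopy sense. Finite
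$\infty$-groupoids are closed under finite limits \cite[Section~3]{GKT}. We
write $\lin$ for their $\infty$-category of spans \cite[Section~6]{GKT},
symmetric monoidal under the cartesian product. We write $B^mA$ for
$K(A,m)$.

A \emph{$p$-groupoid} is a finite $\infty$-groupoid whose homotopy groups are
$p$-groups. A connected noncontractible $p$-groupoid $X$ sits in a fibre
sequence
\begin{equation}\label{eq:principal}
X\stackrel q\longrightarrow X'\longrightarrow B^{m+1}\Z/p,\qquad m\geq1,
\end{equation}
where $X'$ is a connected $p$-groupoid whose homotopy groups have smaller
total order. (Divide the top homotopy group by a subgroup of order $p$ on
which $\pi_1$ acts trivially.) Inductions on $p$-groupoids refer to this
sequence.
\end{blanko}

\begin{blanko}{Cardinality functors.}
A \emph{cardinality functor} over a commutative ring $O$ is a symmetric
monoidal functor $R$ from $\lin$ to $O$-modules which takes finite sums to
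direct sums. A map $f:X\to Y$ gives two spans, hence maps $f^*:R(Y)\to R(X)$
and $f_!:R(X)\to R(Y)$. For $Y=1$ we write $\int_X$ for $f_!$.

The diagonal makes $R(X)$ a commutative algebra, and each $f^*$ an algebra
homomorphism. The \emph{size} of $X$ is $\norm X_R=\int_X1$. The
Beck--Chevalley rule for pullback squares and the projection formula
$f_!(a\cdot f^*b)=f_!(a)\cdot b$ hold, since they are identities of spans.
Each $X$ is self-dual in $\lin$, with evaluation $X\times X\leftarrow X\to1$.
Hence $R(X)$ is finitely generated projective, and
\begin{equation}\label{eq:pairing}
\langle a,b\rangle=\int_Xab
\end{equation}
is a perfect pairing, for which $f_!$ is adjoint to $f^*$.
\end{blanko}

\begin{blanko}{Towers.}\label{towers}
Let $K=(K_0\leftarrow K_1\leftarrow\cdots)$ be a tower of pointed connected
$p$-groupoids, regarded as a pro-object. Put
$$
\Map(K,X)=\colim_i\Map(K_i,X),\qquad H^*(K;A)=\colim_iH^*(K_i;A).
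$$
For example, if $\pi\cong\Z_p^n$, then $B\pi$ denotes the tower
$B(\pi/p^r)$. The functor $\Map(K,-)$ preserves finite limits and finite
sums. By \eqref{eq:principal}, a map of such pro-objects is an equivalence
if it induces an isomorphism on mod $p$ cohomology.

If $\Map(K,X)$ is finite for all finite $X$, or for all $p$-groupoids $X$,
then
$$
R_K(X)=C^{\pi_0\Map(K,X)}
$$
is a cardinality functor on that class. It is the composite of $\Map(K,-)$
with the meta cardinality of \cite[Section~8]{GKT}. Written in terms of
functions, $f^*$ is precomposition, and $\int_X$ weights each component of
$\Map(K,X)$ by its homotopy cardinality.
\end{blanko}

\begin{blanko}{Group schemes.}
Let $v$ be the valuation of $C$ with $v(p)=1$, let $\Cp$ be the completion
of $C$, and put $\Gamma=\operatorname{Gal}(C/L)$. Group schemes are finite,
flat and commutative over $W$, of $p$-power order. The \emph{degree} of $G$
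is $\deg G=v(\operatorname{disc}G)/\norm G$. We use the following known
results.

\begin{enumerate}
\item[(G1)] Degree is additive in short exact sequences, and vanishes
exactly for \'etale group schemes \cite{Raynaud}, \cite{Fargues}. Passage to
the identity component $G^\circ$ is exact.

\item[(G2)] A homomorphism $G\to G'$ which is bijective on $C$-points is an
isomorphism, provided $p$ is odd or both are connected. For $p$ odd this is
\cite[Theorem~3.3.3]{Raynaud}. For $p=2$ it follows by d\'evissage from
\cite[Proposition~3.3.2]{Raynaud}, which says that a simple Galois module with
more than one model has exactly two, one of them \'etale. Under the same
proviso, taking schematic closures shows that a homomorphism injective on
$C$-points is a closed immersion.

\item[(G3)] Connected $p$-divisible groups are the same as commutative formal
Lie groups of finite height. Any $p$-divisible group $\GG$ satisfies
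$\deg\GG[p]=\dim\GG$, and is determined by its Tate module
\cite[Propositions~1 and~2, Theorem~4]{Tate}.

\item[(G4)] The rational Tate module of $\GG$ is Hodge--Tate with weights in
$\{0,1\}$, and the weight $1$ has multiplicity $\dim\GG$ \cite[\S4]{Tate}.
For a Hodge--Tate representation $V$, the weight grading of $\Cp\otimes V$ is
functorial, exact and compatible with tensor products. It is given by a
cocharacter, defined over $\Cp$, of the Zariski closure of the image of
$\Gamma$ in $\GL(V)$ \cite[\S1]{Serre}.
\end{enumerate}
\end{blanko}

\section{Cardinality functors without integrality conditions}
\label{sec:zero}

In this section $R$ is a cardinality functor over $C$, and only its values on
$p$-groupoids are considered. Let $F(X)$ be the finite set of algebra
homomorphisms $R(X)\to C$. Then $F$ is a covariant functor on the homotopy
category, and preserves finite sums and products.

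\begin{lemma}\label{reduced}
We have $R(X)=C^{F(X)}$. Consequently
$$
\int_Xa=\sum_{x\in F(X)}w(x)\,a(x)
$$
for unique scalars $w(x)$, the \emph{masses}, and these are nonzero.
\end{lemma}

\begin{proof}
The second statement follows from the first because \eqref{eq:pairing} is
perfect. For the first we must show that $R(X)$ is reduced. For $B=B^m\Z/p$
this is Cartier's theorem, since $R(B)$ is a commutative Hopf algebra.

Now let $X$ be as in \eqref{eq:principal}. Then $B$ acts on $X$, so the
finite group $H=F(B)$ acts on the algebra $R(X)$. The automorphism
$(b,x)\mapsto(b,bx)$ of $B\times X$ preserves the integral. It pulls
$1_h\otimes a$ back to $1_h\otimes h^*a$, where $1_h$ is the characteristic
function of $h\in H$. Hence $\int_X$ is $H$-invariant. The case $X=B$ shows
that the masses on $B$ have a constant value $w_m$.

Beck--Chevalley for $X\times_{X'}X\simeq B\times X$ gives
$q^*q_!=w_m\sum_hh^*$. If $a\in R(X)$ is nilpotent and $b$ is arbitrary,
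then $\sum_hh^*(ab)$ is therefore a nilpotent element of the image of $q^*$.
By induction this image is a product of copies of $C$, so the sum is zero.
Integrating it gives $\langle a,b\rangle=0$. Thus $a=0$.
\end{proof}

\begin{lemma}\label{weakpb}
Let $P$ be the pullback of $f:X\to Y$ and $f':X'\to Y$. If $x\in F(X)$ and
$x'\in F(X')$ have the same image $y\in F(Y)$, then
$$
\sum_{z\in F(P),\ z\mapsto(x,x')}w(z)=\frac{w(x)\,w(x')}{w(y)}.
$$
In particular, $F(P)\to F(X)\times_{F(Y)}F(X')$ is surjective.
\end{lemma}

\begin{proof}
By adjointness, $f_!1_x=\frac{w(x)}{w(y)}1_y$, and likewise for $x'$. So the
right-hand side is $\langle f_!1_x,f'_!1_{x'}\rangle$. By Beck--Chevalley, so
is the left-hand side.
\end{proof}

\begin{lemma}\label{masses}
The masses are determined by the functor $F$.
\end{lemma}

\begin{proof}
The masses on a sum are those on its summands, so $w_0=1$.
Lemma~\ref{weakpb} for the loop space $B^m\Z/p=\Omega B^{m+1}\Z/p$ gives
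$\norm{F(B^m\Z/p)}\,w_m=1/w_{m+1}$, which determines all the $w_m$.

In the situation \eqref{eq:principal}, Lemma~\ref{weakpb} for
$X\times_{X'}X$ shows that each nonempty fibre of $F(X)\to F(X')$ is an
$H$-orbit, so $w$ is constant on it. The same lemma for \eqref{eq:principal}
itself shows that a nonempty fibre over $x'$ has total mass $w(x')/w_{m+1}$.
We conclude by induction.
\end{proof}

\begin{prop}\label{rep}
There is a tower $K$ such that $\Map(K,X)$ is finite for all $p$-groupoids
$X$, and $R\cong R_K$ on $p$-groupoids.
\end{prop}

\begin{proof}
We build connected $p$-groupoids $K_i$ with compatible elements
$u_i\in F(K_i)$, starting from $K_0=1$. There are two kinds of step.

Given $x\in F(X)$, let $K_{i+1}$ be the component of $K_i\times X$ carrying
$u_{i+1}=(u_i,x)$.

Given $j\leq i$ and maps $f,g:K_j\to X$ with $F(f)u_j=F(g)u_j$, form the
equaliser of the two composites $K_i\to X$. It is a pullback of the diagonal
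of $X$, so by Lemma~\ref{weakpb} it carries a lift $u_{i+1}$ of $u_i$. Let
$K_{i+1}$ be the component carrying this lift.

Up to homotopy there are countably many $p$-groupoids and maps, so all these
steps can be carried out in a single sequence. The natural map
$\pi_0\Map(K,X)\to F(X)$ defined by the $u_i$ is surjective by the steps of
the first kind, and injective by those of the second.

In particular each $H^m(K;\Z/p)=F(B^m\Z/p)$ is finite. So
$\Map(K,B^m\Z/p)$ is finite, and by induction so is every $\Map(K,X)$. Thus
$R_K$ is defined, and has the same functor $F$ as $R$. By
Lemma~\ref{masses} it has the same masses, and hence by adjointness the same
maps $f_!$.
\end{proof}

\section{The formal group of a cardinality functor}
\label{sec:formal}

From here to the end of Section~\ref{sec:conn}, $R$ is a cardinality functor
over $W$, and \emph{either $p$ is odd or $R$ is connected}. Let $F$, $w$ and
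$K$ be associated to $C\otimes_WR$. Thus, for a $p$-groupoid $X$, the set
$F(X)=\pi_0\Map(K,X)$ consists of the $C$-points of $\Spec R(X)$, and has a
natural action of $\Gamma$. The mass $w(x)$ is the homotopy cardinality of
the component $x$.

\begin{blanko}{Eilenberg--Mac\,Lane objects.}
For a finite abelian $p$-group $A$, put
$$
G_m(A)=\Spec R(B^mA).
$$
This is a group scheme, depending additively on $A$, whose group of
$C$-points is $H^m(K;A)$.
\end{blanko}

\begin{lemma}\label{degree}
We have
$$
\deg G_m(A)=\sum_{i=1}^m(-1)^{i-1}\log_p\norm{H^{m-i}(K;A)}.
$$
In particular, $\deg G_1(A)=\log_p\norm A$.
\end{lemma}

\begin{proof}
Every component of $\Map(K,B^mA)$ has $\pi_i=H^{m-i}(K;A)$. So the masses
have a constant value $w$, and the right-hand side is $-v(w)$. The trace form
of $R(B^mA)$ is $w^{-1}$ times the perfect pairing \eqref{eq:pairing}. Hence
its discriminant has valuation $-v(w)\norm{G_m(A)}$.
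\end{proof}

\begin{prop}\label{formal}
The group schemes $G_1(\Z/p^r)^\circ$ form a one-dimensional formal group
$\GG$ of finite height $n\geq1$.

If $R$ is connected, then for every $m\geq1$ the $G_m(\Z/p^r)$ form a
connected $p$-divisible group $\GG_m$ with Tate module $H^m(K;\Z_p)$. Its
height is $h_m=\dim H^m(K;\Fp)$, and its dimension is
$h_{m-1}-h_{m-2}+\cdots\pm h_0$.
\end{prop}

\begin{proof}
Suppose that $H^j(K;-)$ is exact on finite abelian $p$-groups for all $j<m$.
This holds for $m=1$. Given an exact sequence $0\to A'\to A\to A''\to0$, the
sequence
$$
0\to G_m(A')\to G_m(A)\to G_m(A'')
$$
is then exact on $C$-points. By (G2), $G_m(A')$ is a closed subgroup of
$G_m(A)$, and the quotient is a closed subgroup of $G_m(A'')$. By
Lemma~\ref{degree}, $\deg G_m(A)=\deg G_m(A')+\deg G_m(A'')$. So the cokernel
has degree zero and is \'etale. It follows that $G_m(-)^\circ$ is an exact
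functor, and hence that the $G_m(\Z/p^r)^\circ$ form a $p$-divisible group.
By (G3) its dimension is $\deg G_m(\Z/p)$.

For $m=1$ this proves the first statement. If $R$ is connected then
$G_m=G_m^\circ$, so $H^m(K;-)$ is exact as well, and the second statement
follows by induction.
\end{proof}

\begin{blanko}{The comparison map.}\label{comparison}
Let $T\subset H^1(K;\Z_p)$ be the Tate module of $\GG$, and put
$\pi=\Hom(T,\Z_p)\cong\Z_p^n$. The inclusion of $T$ defines a pointed map
$$
K\longrightarrow B\pi.
$$
It is surjective on fundamental groups, because $T/p=\GG[p](C)$ injects into
$H^1(K;\Fp)$.

Each open subgroup $U\subset\pi$ gives a finite cover $K_U\to K$. Its mod $p$
cohomology is $H^*(K;\Fp[\pi/U])$. This is finite in each degree, since
$\Fp[\pi/U]$ is an iterated extension of trivial modules. Let $\Kt$ be the
limit of the $K_U$, so that $H^*(\Kt;A)=\colim_UH^*(K_U;A)$ is a discrete
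$\pi$-module. Passing to the colimit in the spectral sequences of the finite
covers, we get
\begin{equation}\label{eq:HS}
E_2^{s,t}=H^s\bigl(U;H^t(\Kt;A)\bigr)\ \Longrightarrow\ H^{s+t}(K_U;A).
\end{equation}
We write $\pi$ multiplicatively when it acts on a module. The continuous
cohomology of $U\cong\Z_p^n$ is computed by the Koszul complex on the $n$
operators $g-1$, where $g$ runs through a basis of $U$.
\end{blanko}

\section{Finiteness conditions from ramification}
\label{sec:ram}

For $x\in F(X)$, let $L_x\subset C$ be the field generated over $L$ by the
image of $x:R(X)\to C$. Let $\mathfrak d(x)$ be the valuation of the
different of $L_x/L$. If $x$ is sent to $y$ by a map $X\to Y$, then
$L_y\subset L_x$, so $\mathfrak d(y)\leq\mathfrak d(x)$.

\begin{lemma}\label{upper}
For every $p$-groupoid $X$ and every $x\in F(X)$, we have
$\mathfrak d(x)\leq-v(w(x))$.
\end{lemma}

\begin{proof}
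The algebra $R(X)[1/p]$ is the product of the $L_x$, one for each Galois
orbit. On it the pairing is $\sum w(x)\operatorname{Tr}_{L_x/L}(ab)$. The
order $R(X)$ is self-dual and is contained in the maximal order. So the
maximal order contains its own dual. On the factor $L_x$, this dual is
$w(x)^{-1}$ times the inverse different.
\end{proof}

\begin{lemma}\label{lower}
If $y\in\GG[p^r](C)\subset F(B\Z/p^r)$ has exact order $p^r$, then
$\mathfrak d(y)\geq r-1$.
\end{lemma}

\begin{proof}
We may assume $r\geq1$. Choose a coordinate $t$ on $\GG$. Then $y$ is a root
of the power series $\phi=[p^r](t)/[p^{r-1}](t)$. Its constant term is $p$,
so its Weierstrass polynomial is Eisenstein. Therefore $W[y]$ is the ring of
integers of $L_y$, and $\mathfrak d(y)=v(\phi'(y))$. The derivative of
$[p^r](t)$ is $p^r$ times a unit, and nonzero $p$-torsion points have
valuation $1/(p^n-1)$. Hence $\mathfrak d(y)=r-1/(p^n-1)$.
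\end{proof}

\begin{theorem}\label{finite}
Each group $H^m(\Kt;\Fp)$ is finite.
\end{theorem}

\begin{proof}
Coefficients are in $\Fp$ unless shown. We use induction on $m$, starting
from $H^0(\Kt)=\Fp$. Put
$$
c=2^n\sum_{t<m}\dim H^t(\Kt).
$$
For every open $U$, the rows $t<m$ of \eqref{eq:HS} have total dimension at
most $c$. This has two consequences:
\begin{enumerate}
\item[(a)] $\sum_{j<m}\dim H^j(K_U)\leq c$;
\item[(b)] the image $I_U$ of $H^m(K_U)\to H^m(\Kt)^U$ has codimension at
most $c$.
\end{enumerate}
By (b), each $H^m(\Kt)^U$ is finite. So it suffices to find one open subgroup
which fixes all of $H^m(\Kt)$.

Let $\xi\in H^m(\Kt)$ have stabiliser $U$, and let $p^r$ be the exponent of
$A=\pi/U$. We shall bound $r$ independently of $\xi$.

Fix a power $q\geq c$ of $p$, and a basis $g_1,\dots,g_n$ of $\pi$. The
operator $g_i-1$ is nilpotent on $H^m(\Kt)^U/I_U$, so by (b) the operator
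$g_i^q-1=(g_i-1)^q$ vanishes there. We can therefore choose
$\eta_i\in H^m(K_U)$ restricting to $(g_i^q-1)\xi$. Put
$$
\eta=(\eta_1,\dots,\eta_n)\in H^m(K_U;\Fp^n),
$$
and let $S\subset A$ be its stabiliser. If $g\in\pi$ fixes $\eta$, then
$(g-1)\xi$ is fixed by every $g_i^q$, hence by $g^q$. Thus
$(g-1)^{q+1}\xi=0$, and so $g^{pq}\in U$. Since $A$ has $n$ generators, we
obtain $\norm S\leq(pq)^n$.

Now consider the $p$-groupoid
$$
X=\Map(A,B^m\Fp^n)_{hA}\longrightarrow BA,
$$
the homotopy quotient for the translation action of $A$. Let $\rho:K\to BA$
classify the cover $K_U$. The component of $\rho$ in $\Map(K,BA)$ is $BA$.
The fibre of $\Map(K,X)$ over $\rho$ is $\Map(K_U,B^m\Fp^n)$, on which $A$
acts by deck transformations. So $\eta$ defines a point $x\in F(X)$ over
$\rho$, of mass
$$
w(x)=\norm S^{-1}\prod_{i=1}^m\norm{H^{m-i}(K_U;\Fp^n)}^{(-1)^i}.
$$
By (a) we have $-v(w(x))\leq n\log_p(pq)+nc$.

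Choose a surjection $A\to\Z/p^r$. The image of $x$ in $F(B\Z/p^r)$ is given
by a surjective character of $\pi$. It is thus a point $y$ of exact order
$p^r$ in $T/p^r=\GG[p^r](C)$. Lemmas~\ref{lower} and~\ref{upper} now give
$$
r-1\ \leq\ \mathfrak d(y)\ \leq\ \mathfrak d(x)\ \leq\ n\log_p(pq)+nc,
$$
which is the required bound.
\end{proof}

\section{Connected cardinality functors}
\label{sec:conn}

In this section $R$ is connected. Then $T=H^1(K;\Z_p)$, and $\pi$ is the
abelianised fundamental group of $K$. Cohomology with $\Z_p$ coefficients is
the limit over the coefficients $\Z/p^r$, and inverting $p$ gives cohomology
with $\Q_p$ coefficients. Put
$$
H^m=H^m(K;\Q_p),\qquad V=H^1.
$$
By Proposition~\ref{formal} and (G4), each $H^m$ has weights in $\{0,1\}$, and
in $V$ the weight $1$ has multiplicity one.

\begin{lemma}\label{weightone}
Let $m\geq1$. The weight $1$ occurs in every nonzero subquotient of the
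Galois representation $H^m$, and in every nonzero subrepresentation of
$\ext mV$.
\end{lemma}

\begin{proof}
A subrepresentation of $H^m$ determines a saturated sublattice $T'$ of the
Tate module of $\GG_m$. The schematic closures of the $T'/p^r$ in
$\GG_m[p^r]$ are connected, so by (G2) they form a $p$-divisible subgroup.
Hence every subquotient of $H^m$ is the rational Tate module of a connected
$p$-divisible group. If nonzero, such a group has positive dimension, and (G4)
applies.

Suppose that $M\subset\ext mV$ has only the weight $0$. Then
$\Cp\otimes M\subset\ext mV_0$, where $V_0$ is the weight-zero part of
$\Cp\otimes V$. The contractions of $M$ with $\ext{m-1}V^*$ therefore span a
subrepresentation of $V$ contained in $V_0$. It vanishes by the first
statement, so $M=0$.
\end{proof}

\begin{lemma}\label{selfeq}
The action on $F$ of each $\sigma\in\Gamma$ is induced by a pointed
self-equivalence of $K$.
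\end{lemma}

\begin{proof}
The elements $\sigma u_i\in F(K_i)=\pi_0\Map(K,K_i)$ are compatible, so they
lift to a point of $\lim_i\Map(K,K_i)=\Map(K,K)$. This map induces $\sigma$
on $F$. In particular it is bijective on mod $p$ cohomology, so it is an
equivalence. It can be made pointed because $\lim_iK_i$ is connected, the
groups $\pi_1K_i$ being finite.
\end{proof}

\begin{prop}\label{rational}
The cup product $\ext mV\to H^m$ is an isomorphism for all $m$.
\end{prop}

\begin{proof}
By Theorem~\ref{finite}, the spectral sequences \eqref{eq:HS} for $U=\pi$ and
$A=\Z/p^r$ consist of finite groups, and each $H^t(\Kt;\Q_p)$ is
finite-dimensional. We may therefore pass to the limit and invert $p$.

Let $N^t\subset H^t(\Kt;\Q_p)$ be the largest submodule on which $\pi$ acts
unipotently. The Koszul complex is acyclic on the other generalised
eigenspaces of $\pi$. So we obtain a spectral sequence
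$$
H^s(\pi;N^t)\ \Longrightarrow\ H^{s+t},
$$
with bottom row $\ext sV$. We show that $N^t=0$ for $t>0$.

Suppose not, and let $m\geq1$ be minimal with $N=N^m\neq0$. Then
$H^j=\ext jV$ for $j<m$, and there is an exact sequence
\begin{equation}\label{eq:five}
0\to\ext mV\to H^m\to N^\pi\to\ext{m+1}V\to H^{m+1}.
\end{equation}
Moreover, the kernel of the differential
\begin{equation}\label{eq:diff}
H^1(\pi;N)\longrightarrow\ext{m+2}V
\end{equation}
is $E_\infty^{1,m}$, a subquotient of $H^{m+1}$.

\emph{The weight $1$ occurs in $N^\pi$.} We have $h_j=\binom nj$ for $j<m$.
By Proposition~\ref{formal}, the multiplicity of the weight $1$ in $H^m$ is
$$
\binom n{m-1}-\binom n{m-2}+\cdots\pm\binom n0=\binom{n-1}{m-1}.
$$
This is also its multiplicity in $\ext mV$. So $H^m/\ext mV=0$ by
Lemma~\ref{weightone}, and \eqref{eq:five} identifies $N^\pi$ with the kernel
of the cup product $\ext{m+1}V\to H^{m+1}$. This kernel is stable under
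$\Gamma$. It is nonzero because $\pi$ is unipotent on $N$. By
Lemma~\ref{weightone} the weight $1$ occurs in it.

\emph{The grading extends to $N$.} The group of pointed self-equivalences of
$K$ acts on $\pi$, on $N$ and on the spectral sequence. Let $\mathcal P$ be
the Zariski closure of its image in
$$
\GL(V)\times\GL(H^{m+1})\times\GL(N).
$$
The logarithm of the $\pi$-action is a linear map $V^*\otimes N\to N$. Since
the action is unipotent, $H^1(\pi;N)$ is the first cohomology of the Lie
algebra complex
\begin{equation}\label{eq:Lie}
N\longrightarrow V\otimes N\longrightarrow\ext2V\otimes N.
\end{equation}
This complex, the inclusion $N^\pi\to\ext{m+1}V$, the map \eqref{eq:diff} and
the description of its kernel are all equivariant for self-equivalences.
Hence they are equivariant for $\mathcal P$.

The image of $\mathcal P$ in $\GL(V)\times\GL(H^{m+1})$ is closed, and
contains the image of $\Gamma$ by Lemma~\ref{selfeq}. By (G4) it contains the
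Hodge--Tate cocharacter. A surjection of linear algebraic groups maps maximal
tori onto maximal tori, so some positive multiple of this cocharacter lifts to
$\mathcal P$ over $\Cp$. We now extend scalars to $\Cp$. Dividing by the
multiple, we get a grading of $N$ by rational weights, for which all the maps
just listed preserve weights.

In particular, by \eqref{eq:diff}, the weights of $H^1(\pi;N)$ lie in
$\{0,1\}$.

\emph{A class of weight at least $2$.} Choose a basis $x_1,\dots,x_n$ of $V$
with $x_1$ of weight $1$ and the others of weight $0$. The dual basis acts on
$N$ by commuting nilpotent operators $\partial_1,\dots,\partial_n$, and
$\partial_2,\dots,\partial_n$ preserve weights. Let $b$ be the highest weight
of $N$; we have seen that $b\geq1$. There is a nonzero $y\in N$ of weight $b$
killed by $\partial_2,\dots,\partial_n$. In \eqref{eq:Lie} we then have
$$
d(x_1\otimes y)=\sum_i(x_i\wedge x_1)\otimes\partial_iy=0.
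$$
This cocycle has weight $b+1$, whereas coboundaries have weights at most $b$.
So the weight $b+1\geq2$ occurs in $H^1(\pi;N)$, a contradiction.
\end{proof}

\begin{theorem}\label{torus}
The comparison map $K\to B\pi$ is an equivalence.
\end{theorem}

\begin{proof}
By Propositions~\ref{formal} and~\ref{rational},
$\dim H^j(K;\Fp)=\dim H^j=0$ for $j>n$. Filtering $\Fp[\pi/U]$ by trivial
modules, we get the same vanishing for each $K_U$, and hence for $\Kt$. Let
$t$ be maximal with $M=H^t(\Kt;\Fp)\neq0$. The corner of \eqref{eq:HS} gives
$$
H^{n+t}(K;\Fp)=H^n(\pi;M),
$$
which is isomorphic to the module of coinvariants of $M$. By
Theorem~\ref{finite}, $M$ is finite, so its coinvariants under the pro-$p$
group $\pi$ are nonzero. Therefore $t=0$. By \eqref{eq:HS}, the comparison
map is an isomorphism on mod $p$ cohomology.
\end{proof}

It remains to pass from $p$-groupoids to all finite $\infty$-groupoids. For
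every finite $X$ there is a \emph{Sylow map} $j:P\to X$, that is, a map which
is bijective on components and is the inclusion of a Sylow $p$-subgroup on
each homotopy group \cite{PS}.

\begin{lemma}\label{sylow}
For a Sylow map $j$, the element $j_!1$ is a unit. Hence $j^*$ is injective
and $j_!$ is surjective.
\end{lemma}

\begin{proof}
Let $Y$ be connected and finite, with homotopy groups of order prime to $p$.
We show by induction on the truncation level that $\norm Y_R$ is a unit. For
a point $e:1\to Y$ we have $e^*e_!1=\norm{\Omega Y}_R$. This is a unit by
induction, since $\Omega Y$ has $\norm{\pi_1Y}$ equivalent components. As
$R(Y)$ is local, $e_!1$ is a unit. By the projection formula it is killed by
$\ker e^*$. So $R(Y)=W$, and $\int_Ye_!1=1$ gives
$\norm Y_R=\norm{\Omega Y}_R^{-1}$.

Each fibre of $j$ is a sum of copies of such a $Y$, and the number of copies
is prime to $p$. Thus $j_!1$ restricts to a unit at every point of $X$, and
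is a unit by connectedness of $R$. Finally, $j_!j^*$ is multiplication by
$j_!1$.
\end{proof}

\begin{cor}\label{character}
There is a $\Gamma$-equivariant isomorphism $C\otimes_WR\cong R_{B\pi}$ on all
of $\lin$.
\end{cor}

\begin{proof}
The functor $R_{B\pi}$ is defined on all of $\lin$, because $\pi$ is finitely
generated and has finite cohomology with finite coefficients. By
Lemma~\ref{sylow}, $C\otimes R(X)$ embeds in $C\otimes R(P)$. So it is
reduced, and $F(P)\to F(X)$ is surjective. Hence Lemma~\ref{weakpb} holds for
all finite $\infty$-groupoids, with the same proof.

The comparison map gives elements $\rho_r\in F(B(\pi/p^r))$, which define a
natural map
$$
\pi_0\Map(B\pi,X)\longrightarrow F(X).
$$
It is equivariant, where $\sigma\in\Gamma$ acts on the source by
precomposition with the transpose of its action on $T$. It is bijective for
$p$-groupoids by Theorem~\ref{torus}, and so surjective for all $X$.

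For injectivity, suppose that $f,g:B(\pi/p^r)\to X$ agree on $\rho_r$. Then
$\rho_r$ lifts to their equaliser, and further along a Sylow map to a
$p$-groupoid. By the case of $p$-groupoids, the projection
$B\pi\to B(\pi/p^r)$ lifts to the equaliser too. So $f$ and $g$ are homotopic
on $B\pi$.

We thus have an isomorphism of algebras $C\otimes R(X)\cong R_{B\pi}(X)$
commuting with all $f^*$. By Proposition~\ref{rep} it commutes with $f_!$ for
maps of $p$-groupoids. Let $f:Y\to X$ be any map, with $m$-truncated fibres;
we use induction on $m\geq0$. By Beck--Chevalley along a Sylow map of $X$ and
Lemma~\ref{sylow}, we may assume that $X$ is a $p$-groupoid. If $m=0$, then
so is $Y$. Otherwise take a Sylow map $j:P\to Y$. As $\pi_iY$ is a $p$-group
for $i>m$, the fibres of $j$ are $(m-1)$-truncated. The isomorphism therefore
commutes with $j_!$ and with $(fj)_!$. Since $j_!$ is surjective, it commutes
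with $f_!$.
\end{proof}

\section{The classification}
\label{sec:E}

\begin{blanko}{Morava $E$-theory.}\label{Efacts}
Let $E$ be the Morava $E$-theory of a one-dimensional formal group of height
$n$ over $k$, so that $E^0=W[[u_1,\dots,u_{n-1}]]$ carries its universal
deformation. We need three known facts.

First, $X\mapsto E^X$ is an additive symmetric monoidal functor from $\lin$ to
perfect $E$-modules. This combines \cite{HL} and \cite{Harpaz} with the fact
that dualisable $K(n)$-local $E$-modules are perfect
\cite[Proposition~10.11]{Mathew}. Second, $E^*(X)[1/p]$ is even and is
projective over $E^*[1/p]$, by the character isomorphism \cite{HKR},
\cite{Lurie}. Third, the quotient of $E$ by a regular sequence in $E^0$ admits
the structure of an associative $E$-algebra \cite{Angeltveit}.
\end{blanko}

\begin{prop}\label{existence}
Every one-dimensional formal group $\GG$ of finite height over $W$ is the
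formal group of a connected cardinality functor.
\end{prop}

\begin{proof}
Let $E$ belong to the special fibre of $\GG$. Then $\GG$ is classified by a
map $E^0\to W$, $u_i\mapsto a_i$. Let $D$ be the quotient of $E$ by the
regular sequence $(u_i-a_i)$, with an associative structure. It is even
periodic with $\pi_0D=W$. Put
$$
R(X)=\pi_0(D\otimes_EE^X)/\text{torsion}.
$$
This is an additive functor on $\lin$. By \ref{Efacts}, it is a lattice in
the symmetric monoidal functor $L\otimes_{E^0}E^0(X)$, and the odd homotopy
groups of $D\otimes_EE^X$ are torsion.

Since $W$ is a principal ideal domain, a perfect left or right $D$-module is a
sum of shifts of $D$ and of modules $D/p^j$. So the K\"unneth map is an
isomorphism modulo torsion, and $R(X\times Y)=R(X)\otimes R(Y)$ as lattices.
Thus $R$ is a cardinality functor.

We have $D\otimes_EE^X=D^X$. For $X$ connected, an element of $\pi_0D^X$ is
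invertible if and only if its value at a point is. Hence $R$ is connected.
Finally, $R(B\Z/p^r)=W[[t]]/[p^r](t)$ is the coordinate ring of $\GG[p^r]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Part (1) is Proposition~\ref{formal}, and part (2) is
Corollary~\ref{character}. Part (3) follows from Proposition~\ref{formal} and
Theorem~\ref{torus}, since $H^m(B\pi;\Z_p)=\ext mT$.

Taking Galois invariants in (2) shows that $\GG$ determines $R[1/p]$.
Conversely, $R[1/p]$ determines the Galois module $T$, hence $\GG$ by (G3).
So $R\mapsto\GG$ is well defined and injective on isogeny classes. It is
surjective by Proposition~\ref{existence}.
\end{proof}

\begin{blanko}{Numerical consequences.}
For a connected cardinality functor over $W$, the single number
$\norm{B\Z/p}_R$ determines all sizes and all ranks. It equals $p^{n-1}$ for
some $n\geq1$, and then
$$
\norm{B^m\Z/p}_R=p^{\binom{n-1}m},\qquad
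\operatorname{rank}R(B^m\Z/p)=p^{\binom nm}.
$$
For a finite group $G$, the rank of $R(BG)$ is the number of conjugacy classes
of commuting $n$-tuples of elements of $p$-power order.
\end{blanko}

\begin{blanko}{Character rings.}
Suppose $n=1$ and $k$ is algebraically closed, so that $\GG$ is the
multiplicative group. Choosing a generator of $T$ identifies $R(BG)$, for a
$p$-group $G$, with a lattice of class functions. For $G$ cyclic, this lattice
contains the linear characters. By pullback and induction it contains all
characters of any $p$-group, since these are sums of monomial ones. The
$W$-span of the characters is already self-dual, so it equals $R(BG)$. In this
case the axioms therefore recover the character ring exactly.
\end{blanko}

\begin{blanko}{Ramified coefficients.}
Some hypothesis on the coefficient ring is necessary. Let $O=\overline\Z_p$,
and consider the functions on $\pi_0\Map(S^1\times S^1,X)$ with values in
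$\overline\Q_p$. Viewing this mapping space as the free loop space of
$\Map(S^1,X)$, let $R_1(X)$ be the $O$-span of the characters of local systems
on $\Map(S^1,X)$. By restriction and induction of representations, $R_1$ is a
cardinality functor. Exchanging the two circles gives another, $R_2$. Put
$$
R(X)=\sum_{c\in\overline\Q_p^\times}\bigl(c\,R_1(X)\cap c^{-1}R_2(X)\bigr).
$$
This is stable under spans. Choose a basis $(e_i)$ of $R_1(X)$ and scalars
$c_i$ such that $(c_i^2e_i)$ is a basis of $R_2(X)$. Then $(c_ie_i)$ is a
basis of $R(X)$. It follows that $R$ satisfies the K\"unneth formula, and so
is a cardinality functor.

Now take $X=B\Z/p$, so that we are dealing with functions of
$(x,y)\in(\Z/p)^2$. Let $\zeta$ be a primitive $p$th root of unity, and put
$\lambda=\zeta-1$ and $s(x)=(\zeta^x-1)/\lambda$. For $0\leq a<p$, the powers
$s^a$ are a basis of the $O$-valued functions on $\Z/p$, and the
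$(\lambda s)^a$ are a basis of the span of the characters. Hence $R(B\Z/p)$
has the basis $\lambda^{(a+b)/2}s(x)^as(y)^b$, and its reduction is
$\overline{\mathbb F}_p[t_1,t_2]/(t_1^p,t_2^p)$. This is not the $p$-torsion
of a one-dimensional formal group.
\end{blanko}

\begin{blanko}{Remarks.}
Two questions are not settled here. For $n\geq2$, we do not know whether
isogenous connected cardinality functors are isomorphic. We also do not
classify the functors that are not connected. Examples are
$X\mapsto R(\Map(K',X))$, with $R$ connected and $K'$ a connected finite
complex. For odd $p$, Proposition~\ref{formal} and Theorem~\ref{finite} show
that every cardinality functor over $W$ still has a one-dimensional formal
group, and that its tower $K$ fibres over $B\Z_p^n$ with fibre of finite mod
$p$ type. We do not know whether this fibration is always trivial.
\end{blanko}

\begin{thebibliography}{99}

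\bibitem{Angeltveit} V.~Angeltveit, \emph{Topological Hochschild homology and
cohomology of $A_\infty$ ring spectra}, Geom. Topol. 12 (2008).

\bibitem{BD} J.~Baez and J.~Dolan, \emph{From finite sets to Feynman
diagrams}, in Mathematics Unlimited---2001 and Beyond, Springer, 2001.

\bibitem{BHW} J.~Baez, A.~Hoffnung and C.~Walker, \emph{Higher dimensional
algebra VII: groupoidification}, Theory Appl. Categ. 24 (2010).

\bibitem{BM} S.~Ben-Moshe, \emph{Higher semiadditivity in transchromatic
homotopy theory}, arXiv:2411.00968.

\bibitem{BCSY} S.~Ben-Moshe, S.~Carmeli, T.~Schlank and L.~Yanovski,
\emph{Chromatic cardinalities via redshift}, arXiv:2310.00275.

\bibitem{Brown} E.~H.~Brown, \emph{Cohomology theories}, Ann. of Math. 75
(1962).

\bibitem{BL} V.~Buchstaber and A.~Lazarev, \emph{Dieudonn\'e modules and
$p$-divisible groups associated with Morava $K$-theory of
Eilenberg--Mac\,Lane spaces}, Algebr. Geom. Topol. 7 (2007).

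\bibitem{CSY} S.~Carmeli, T.~Schlank and L.~Yanovski, \emph{Ambidexterity and
height}, Adv. Math. 385 (2021).

\bibitem{Fargues} L.~Fargues, \emph{La filtration de Harder--Narasimhan des
sch\'emas en groupes finis et plats}, J. Reine Angew. Math. 645 (2010).

\bibitem{Fontaine} J.-M.~Fontaine, \emph{Il n'y a pas de vari\'et\'e
ab\'elienne sur $\Z$}, Invent. Math. 81 (1985).

\bibitem{FLS} M.~Freedman, L.~Lov\'asz and A.~Schrijver, \emph{Reflection
positivity, rank connectivity, and homomorphism of graphs}, J. Amer. Math.
Soc. 20 (2007).

\bibitem{GKT} I.~G\'alvez-Carrillo, J.~Kock and A.~Tonks, \emph{Homotopy
linear algebra}, Proc. Roy. Soc. Edinburgh Sect. A 148 (2018).

\bibitem{Harpaz} Y.~Harpaz, \emph{Ambidexterity and the universality of finite
spans}, Proc. Lond. Math. Soc. 121 (2020).

\bibitem{HKR} M.~Hopkins, N.~Kuhn and D.~Ravenel, \emph{Generalized group
characters and complex oriented cohomology theories}, J. Amer. Math. Soc. 13
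(2000).

\bibitem{HL} M.~Hopkins and J.~Lurie, \emph{Ambidexterity in $K(n)$-local
stable homotopy theory}, preprint, 2013.

\bibitem{Lurie} J.~Lurie, \emph{Elliptic cohomology III: tempered cohomology},
preprint, 2019.

\bibitem{Mathew} A.~Mathew, \emph{The Galois group of a stable homotopy
theory}, Adv. Math. 291 (2016).

\bibitem{PS} M.~Prasma and T.~Schlank, \emph{Sylow theorems for
$\infty$-groups}, Topology Appl. 222 (2017).

\bibitem{Quinn} F.~Quinn, \emph{Lectures on axiomatic topological quantum
field theory}, in Geometry and Quantum Field Theory, Amer. Math. Soc., 1995.

\bibitem{Ragimov} S.~Ragimov, \emph{Higher semiadditive character theory},
arXiv:2607.07431.

\bibitem{RW} D.~Ravenel and W.~S.~Wilson, \emph{The Morava $K$-theories of
Eilenberg--MacLane spaces and the Conner--Floyd conjecture}, Amer. J. Math.
102 (1980).

\bibitem{Raynaud} M.~Raynaud, \emph{Sch\'emas en groupes de type
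$(p,\dots,p)$}, Bull. Soc. Math. France 102 (1974).

\bibitem{Serre} J.-P.~Serre, \emph{Groupes alg\'ebriques associ\'es aux
modules de Hodge--Tate}, Ast\'erisque 65 (1979).

\bibitem{Tate} J.~Tate, \emph{$p$-divisible groups}, in Proceedings of a
Conference on Local Fields (Driebergen, 1966), Springer, 1967.

\bibitem{Yuan} A.~Yuan, \emph{The sphere of semiadditive height $1$},
arXiv:2208.12844.

\end{thebibliography}

\end{document}
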